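\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,esint}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Det}{\mathcal Det\,\mathcal D^2}

\begin{document}

\title[Convexity of weakly regular hypersurfaces]{Local and global convexity of weakly regular hypersurfaces of nonnegative distributional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$ and $\alpha>2/3$. We show that a $C^{1,\alpha}$ isometric immersion into $\R^{n+1}$ of an $n$-dimensional $C^1$ metric of positive distributional sectional curvature is locally strictly convex. No completeness or boundary condition is needed. If the metric is complete and its curvature is nonnegative, the image is convex or is a cylinder over a curve. We also prove that $C^{1,\alpha}$ very weak solutions of the Monge-Amp\`ere equation with positive data on an arbitrary planar domain are locally convex up to sign, which settles a problem of Lewicka and Pakzad. All the results hold for $C^1$ maps in a critical Besov class. The proofs replace degree theory by a minimum principle for the slopes along parallel segments.
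\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Background}
A $C^2$ hypersurface of positive sectional curvature is locally convex, by the Gauss equation. A smooth complete hypersurface of nonnegative sectional curvature is convex or cylindrical, by Sacksteder \cite{Sa} and Hartman and Nirenberg \cite{HN}. Both facts fail for the $C^1$ immersions of Nash and Kuiper. For surfaces the first one still fails in $C^{1,\alpha}$, $\alpha<1/3$ \cite{CHI}.

In the other direction, Borisov \cite{Bo} proved that closed surfaces of positive curvature remain convex in $C^{1,\alpha}$, $\alpha>2/3$. Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} found a short proof, and Pakzad \cite{Pa} extended the theorem to embeddings of complete $C^{1,\alpha}$ metrics of nonnegative, nonzero distributional curvature. For smooth metrics, Newell and Nguyen \cite{NN} recently treated spheres, and caps with planar boundary, in $C^1\cap W^{5/3,3}$. The proofs in \cite{CDS,Pa,NN} compute the degree of the Gauss map and then invoke Pogorelov's theory of surfaces of bounded extrinsic curvature \cite{Po}. That theory is two-dimensional, and the convexity theorems drawn from it have global hypotheses.

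The local problem has resisted this approach. A local statement for $C^{2,\beta}$ metrics on surfaces appears in \cite{CDS}, which should be read together with its erratum. For the very weak Monge-Amp\`ere equation, convexity on arbitrary domains was announced in \cite[Theorem 1.4]{LP}. According to \cite{Pa} the intended proof had a gap, and the problem is listed there as open. It is also conjectured in \cite{Pa} that the H\"older hypothesis can be relaxed to $B^{1+s}_{2/s,\infty}$, $s>2/3$. When there are two square integrable derivatives, the two-dimensional local theory is due to \v Sver\'ak \cite{Sv}; see also \cite{LMP,HV}.

Here we solve the local problem, prove the conjectured convexity statements for $C^1$ maps, and remove the restriction on the dimension. We do not reach the exponent $1/2$ conjectured by Gromov \cite{Gr}. In the range $1/2<\alpha\le2/3$ we obtain only Corollary \ref{half}.

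The main observation is the following. For a function $v(s,t)$, put
$$
E(c,t)=\frac12\int\big(\partial_sv(s,t)-c\big)_+^2\,ds,
$$
the integral being taken over an interval at whose ends $\partial_sv<c$. If $\det\nabla^2v\ge1$, then $E$ is superharmonic in $(c,t)$. As $E$ is nonnegative and vanishes for large $c$, it vanishes identically. So $\partial_sv$ is monotone in $s$. This is akin to the classical harmonicity of the partial Legendre transform, but $E$ is defined without any convexity and involves only first derivatives.

\subsection{Main results}
For $w\in C^1(\Omega,\R^m)$, with $\Omega\subset\R^n$ open, let
$$
d_\e(x):=\Big(\fint_{B_\e}|\nabla w(x+h)-\nabla w(x)|^3\,dh\Big)^{1/3}.
$$

\begin{definition}
The $C^1$ map $w$ satisfies condition {\rm(B)} if
$$
\liminf_{\e\to0}\ \e^{-2}\int_Vd_\e^3\,dx=0\qquad\text{for every }V\Subset\Omega.
$$
A $C^1$ map on a smooth manifold satisfies {\rm(B)} if it does so in every chart.
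\end{definition}

The condition is modelled on the criterion for energy conservation in \cite{CCFS}. It holds in $C^{1,\alpha}$ for $\alpha>2/3$, in the little H\"older space $c^{1,2/3}$, and in $C^1\cap W^{5/3,3}$. Writing $\delta_h$ for the increment, we have
\begin{equation}\label{interp}
\|\delta_h\nabla w\|_{L^3}^3\le\|\delta_h\nabla w\|_{L^\infty}^{3-p}\,\|\delta_h\nabla w\|_{L^p}^p\qquad(1\le p<3).
\end{equation}
Hence (B) also holds in $C^1\cap B^{1+s}_{2/s,\infty}$ for $2/3<s<1$, in $C^1\cap W^{2,2}$, and for $C^{1,\alpha}$ maps with $\alpha>1/2$ and $\nabla w\in BV_{loc}$.

In coordinates, the $(0,4)$ curvature tensor of a smooth metric has the form
\begin{equation}\label{riem}
\Rm(g)=Lg+Q(g,\nabla g).
\end{equation}
Here $L$ is a homogeneous second order linear operator with constant coefficients, and $Q$ is quadratic in $\nabla g$ with coefficients smooth in $g$. For $g\in C^1$, \eqref{riem} defines a distribution which depends continuously on $g$ in the $C^1$ topology. It is therefore still a tensor. As in \cite{EKOV}, we write $\sec_g\ge\kappa$ if
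$$
\Rm(g)(X,Y,Y,X)\ge\kappa\,|X\wedge Y|_g^2\quad\text{in }\mathcal D'
$$
for all smooth vector fields $X,Y$. For $n=2$ this is a lower bound on the distributional Gaussian curvature. Below, $M$ is a smooth connected manifold without boundary, of dimension $n\ge2$.

\begin{theorem}\label{local}
Let $g$ be a $C^1$ metric on $M$ with $\sec_g\ge\kappa>0$, and let $u:(M,g)\to\R^{n+1}$ be a $C^1$ isometric immersion satisfying {\rm(B)}. Then every point of $M$ has a neighborhood whose image is, up to a rigid motion, the graph of a strictly convex function. If $n=2$ and $g$ is smooth, then $u$ is smooth.
\end{theorem}

We call an immersion {\em cylindrical} if all its tangent spaces contain a fixed linear subspace of dimension $n-1$. If it is also complete, its image is a cylinder over a plane curve.

\begin{theorem}\label{global}
Let $g$ be a complete $C^1$ metric on $M$ with $\sec_g\ge0$, and let $u:(M,g)\to\R^{n+1}$ be a $C^1$ isometric immersion satisfying {\rm(B)}. Then $u$ is cylindrical, or it is an embedding onto the boundary of a convex set. If $\Rm(g)\ne0$, the second alternative holds.
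\end{theorem}

Even for $n=2$ and $u\in C^{1,\alpha}$ this goes beyond \cite{Pa}, since the metric is only $C^1$ and injectivity is a conclusion. Our third result concerns the very weak Monge-Amp\`ere equation
\begin{equation}\label{MA}
\Det v:=-\tfrac12\operatorname{curl}\operatorname{curl}(\nabla v\otimes\nabla v)=f\quad\text{in }\mathcal D'(\Omega).
\end{equation}

\begin{theorem}\label{ma}
Let $\Omega\subset\R^2$ be open and connected, and let $v\in C^1(\Omega)$ satisfy {\rm(B)} and \eqref{MA}. Assume that either
\begin{itemize}
\item[(i)] the distribution $f$ is locally bounded below by positive constants, or
\item[(ii)] $\Omega=\R^2$, $f\ge0$ and $f\ne0$.
\end{itemize}
Then $v$ or $-v$ is locally convex, and its Monge-Amp\`ere measure in the sense of Alexandrov is $f$. In case {\rm(i)} the convexity is strict, and $v\in C^{2,\beta}_{loc}$ if $f\in C^{0,\beta}_{loc}$, $0<\beta<1$.
\end{theorem}

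\begin{corollary}\label{half}
Let $\alpha>1/2$, and let $v\in C^{1,\alpha}(\Omega)$ solve \eqref{MA} with $f$ as in {\rm(i)}. Let $S$ be the set of points having no neighborhood on which $v$ is convex or concave. Then $S$ is empty if and only if $v$ satisfies {\rm(B)}. If $S$ is not empty, it has a compact subset of upper Minkowski dimension at least $3\alpha$.
\end{corollary}

\begin{remark}
Nonnegative curvature does not suffice for the local statements, as the classical example $s^3(1+t^2)$ shows near the origin. Nor can the continuity of the gradient be omitted from the Besov conjecture of \cite{Pa}. Indeed, the cone $v=r(1+\frac12\cos2\theta)$ lies locally in $B^{1+s}_{2/s,\infty}$ for all $0<s<1$, satisfies $\Det v=\frac{5\pi}8\delta_0$, and is neither convex nor concave.
\end{remark}

Section \ref{s2} introduces a class of $C^1$ functions and proves the minimum principle for it. Section \ref{s3} describes the graphs of these functions. Theorems \ref{local} and \ref{global} are proved in Section \ref{s4}, and the two remaining statements in Section \ref{s5}.

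\section{A minimum principle for the very weak Hessian}\label{s2}

For a smooth function $w$ and $e,\xi\in\R^n$, write
$$
[w]_{e,\xi}:=\partial_e^2w\,\partial_\xi^2w-(\partial_e\partial_\xi w)^2.
$$

\begin{definition}
Let $\kappa\ge0$ and let $\Omega\subset\R^n$ be open. A function $v\in C^1(\Omega)$ belongs to $\A_\kappa(\Omega)$ if for every open $V\Subset\Omega$ there are smooth $v_k\to v$ in $C^1(\overline V)$ such that
\begin{equation}\label{class}
\liminf_{k\to\infty}\int_V\Phi(x,\nabla v_k)\,[v_k]_{e,\xi}\,dx\ \ge\ \kappa\,|e\wedge\xi|^2\int_V\Phi(x,\nabla v)\,dx
\end{equation}
for all $e,\xi\in\R^n$ and all smooth $\Phi\ge0$ which vanish for $x$ outside a compact subset of $V$.
\end{definition}

The class is invariant under rigid motions of $\R^n$, addition of affine functions, and change of sign.

A subscript $\e$ will denote convolution with a standard nonnegative mollifier. We need a pointwise form of the commutator estimate of \cite{CET,CDS}.

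\begin{lemma}\label{comm}
Let $w\in C^1(\Omega,\R^m)$ satisfy {\rm(B)}, let $V\Subset\Omega$, and put
$$
r^\e:=\nabla w_\e^T\nabla w_\e-(\nabla w^T\nabla w)_\e.
$$
Then along some sequence $\e\to0$,
$$
\int_V|\nabla r^\e|^2+(1+|\nabla^2w_\e|)\,|\nabla r^\e|\,dx\longrightarrow0.
$$
\end{lemma}

\begin{proof}
Neither $r^\e$ nor $\nabla^2w_\e$ changes when a constant matrix is subtracted from $\nabla w$. Subtracting $\nabla w(x)$ and differentiating the kernel gives
$$
|\nabla^2w_\e(x)|\le C\e^{-1}d_\e(x),\qquad|\nabla r^\e(x)|\le C\e^{-1}d_\e(x)^2.
$$
Since $d_\e$ is bounded, both $|\nabla r^\e|^2$ and $|\nabla^2w_\e||\nabla r^\e|$ are at most $C\e^{-2}d_\e^3$. The remaining term is handled by the Cauchy-Schwarz inequality.
\end{proof}

\begin{lemma}\label{maclass}
If $v$ satisfies {\rm(B)} and \eqref{MA} with $f\ge\kappa\ge0$, then $v\in\A_\kappa(\Omega)$.
\end{lemma}

\begin{proof}
In the plane $[w]_{e,\xi}=|e\wedge\xi|^2\det\nabla^2w$, and
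$$
\det\nabla^2v_\e=f_\e-\tfrac12\operatorname{curl}\operatorname{curl}r^\e\ge\kappa-\tfrac12\operatorname{curl}\operatorname{curl}r^\e.
$$
Multiply by $\Phi(x,\nabla v_\e)$, whose gradient is bounded by $C(1+|\nabla^2v_\e|)$. Then integrate the last term by parts once and use Lemma \ref{comm}.
\end{proof}

\begin{definition}
A compact segment $I\subset\Omega$ parallel to $e\ne0$ is a {\em crest} of $v$ in the direction $e$ if $\max_I\partial_ev$ is strictly larger than the values of $\partial_ev$ at both endpoints. A point where this maximum is attained is a {\em top} of the crest.
\end{definition}

Since $e$ may be replaced by $-e$, interior minima give crests as well. So if $v$ has no crest, then $\partial_ev$ is monotone on every segment parallel to $e$, for every $e$.

\begin{proposition}\label{key}
Let $v\in\A_\kappa(\Omega)$ have a crest $I$ in the direction $e$. Then $\kappa=0$, and
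$$
\max_{I+y}\partial_ev=\max_I\partial_ev\qquad\text{for all small }y\perp e.
$$
\end{proposition}

\begin{proof}
Take coordinates $(s,y)\in\R\times\R^{n-1}$ with $e=(1,0)$ and $I=[a,b]\times\{0\}$. Put $p=\partial_sv$ and $m(y)=\max_{[a,b]}p(\cdot,y)$. Choose $c_0$ and an open ball $B\ni0$ such that $[a,b]\times\overline B\subset\Omega$ and
$$
\max\{p(a,y),p(b,y)\}<c_0<m(y)\qquad\text{for }y\in\overline B.
$$
On $(c_0,\infty)\times B$ consider the continuous function
$$
E(c,y):=\frac12\int_a^b(p(s,y)-c)_+^2\,ds\ \ge0.
$$
It vanishes exactly when $c\ge m(y)$. We claim that for every unit vector $\xi\perp e$,
\begin{equation}\label{super}
\partial_\xi^2E+\kappa\,\partial_c^2E\le0\quad\text{in }\mathcal D'.
\end{equation}

Let $\chi\in C_c^\infty(c_0,\infty)$ and $\varphi\in C_c^\infty(B)$ be nonnegative, and set $F(q)=\frac12\int(q-c)_+^2\chi(c)\,dc$. Then $F''=\chi$, and $F=0$ on $(-\infty,c_0]$. Every smooth $w$ satisfies
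$$
\partial_\xi^2\big(F(\partial_sw)\big)=\partial_s\big(F'(\partial_sw)\,\partial_\xi^2w\big)-\chi(\partial_sw)\,[w]_{e,\xi}.
$$
Take $w=v_k$, multiply by $\varphi(y)$ and integrate over $[a,b]\times B$. For large $k$ we have $\partial_sv_k<c_0$ on a fixed neighborhood of $\{a,b\}\times\overline B$. So there is no boundary term, and a cutoff in $s$ may be inserted in the last term without changing it. By \eqref{class},
$$
\int F(p)\,\partial_\xi^2\varphi\,ds\,dy+\kappa\int\chi(p)\,\varphi\,ds\,dy\le0.
$$
The left side equals $\int E\,(\partial_\xi^2+\kappa\partial_c^2)(\chi\varphi)\,dc\,dy$. Thus the convolutions of $E$ with product mollifiers satisfy \eqref{super}, and so does $E$.

Suppose that $\kappa>0$. Then $\Delta_yE+(n-1)\kappa\,\partial_c^2E\le0$. As $E$ attains its minimum $0$, the strong minimum principle gives $E\equiv0$. This contradicts $m>c_0$.

So $\kappa=0$, and each $E(c,\cdot)$ is concave. A nonnegative concave function on $B$ which vanishes at one point vanishes identically. Hence $m$ is constant.
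\end{proof}

\begin{proposition}\label{twist}
Let $v\in\A_\kappa(\Omega)$ be affine on a nondegenerate segment $I\subset\Omega$. Then $\kappa=0$ and $\nabla v$ is constant on $I$.
\end{proposition}

\begin{proof}
We may assume that $v=0$ on $I$. Fix a two-plane containing $I$, with orthonormal coordinates $(s,t)$ in which $I=[a,b]\times\{0\}$. Use \eqref{class} with $\Phi=\Phi(x)$, integrate by parts, and let $\Phi$ concentrate on this plane. Since $\nabla v$ is continuous, the restriction of $v$ satisfies
\begin{equation}\label{plane}
\kappa\int\Phi\le\int\Phi_{st}\,v_sv_t-\tfrac12\Phi_{tt}\,v_s^2-\tfrac12\Phi_{ss}\,v_t^2
\end{equation}
for all test functions $\Phi(s,t)\ge0$. The same inequality holds for $v^\lambda(s,t)=v(s,\lambda t)/\lambda$. Let $\gamma(s)=v_t(s,0)$. As $\lambda\to0$, we have $v^\lambda\to t\gamma$ and $v^\lambda_t\to\gamma$ uniformly on $R=[a,b]\times[-1,1]$.

By mollification we may take $\Phi=\varphi(s)^2(1-|t|)_+^2$ with $\varphi\in C_c^\infty(a,b)$. The singular part of $\Phi_{tt}$ is supported on $I$, where $v^\lambda_s=0$. Therefore
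\begin{equation}\label{plane2}
\frac{2\kappa}3\int_a^b\varphi^2\le\int_R\Phi_{st}\,v^\lambda_sv^\lambda_t-\varphi^2(v^\lambda_s)^2-\tfrac12\Phi_{ss}\,(v^\lambda_t)^2.
\end{equation}
As $|\Phi_{st}|\le4|\varphi\varphi'|$, this bounds $\varphi v^\lambda_s$ in $L^2(R)$, for every $\varphi$. Hence $\gamma\in W^{1,2}_{loc}(a,b)$ and $\varphi v^\lambda_s\rightharpoonup\varphi\,t\gamma'$.

We pass to the limit in \eqref{plane2}, using lower semicontinuity for the middle term. The first and third terms on the right converge to $\mp\frac23\int(\varphi^2)'\gamma\gamma'$, and so they cancel. We are left with
$$
\kappa\int_a^b\varphi^2\le-\int_a^b\varphi^2\,(\gamma')^2.
$$
Thus $\kappa=0$ and $\gamma$ is constant. Since the plane was arbitrary, $\nabla v$ is constant on $I$.
\end{proof}

\section{The graph of $v$ as a convex or ruled hypersurface}\label{s3}

\subsection{Graphs without crests}

\begin{proposition}\label{convex}
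Let $\Omega\subset\R^n$ be open and convex, and let $v\in\A_\kappa(\Omega)$. If $v$ has no crest, then $v$ or $-v$ is convex. If $\kappa>0$, then $v$ or $-v$ is strictly convex.
\end{proposition}

\begin{proof}
Assume that there is no crest; by Proposition \ref{key} this is automatic when $\kappa>0$. Put
$$
G(a,b)=(\nabla v(a)-\nabla v(b))\cdot(a-b).
$$
We must show that $G$ does not change sign. If $G(a,b)=0$, monotonicity shows that $v$ is affine on $[a,b]$, and then $\nabla v$ is constant there by Proposition \ref{twist}. Hence the level sets of $\nabla v$ are convex, and $G(a,b)=0$ exactly when $a$ and $b$ lie in the same level set. If $\kappa>0$, this happens only for $a=b$.

Suppose that $G(a,b)>0>G(a,b')$. Then $G(a,a')=0$ for some $a'\in(b,b')$. Moving $a$ to $a'$ inside their common level set, we find $G(a',b)>0>G(a',b')$. This contradicts monotonicity on $[b,b']$.

So, unless $v$ is affine, each function $G(a,\cdot)$ has a well-defined sign $\sigma(a)$. By the symmetry of $G$, we have $\sigma(a)=\sigma(b)$ whenever $a$ and $b$ lie in different level sets. It follows that $\sigma$ is constant.
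\end{proof}

\subsection{Graphs with a crest}
We next show that a crest forces the graph to contain a flat piece of codimension one. For smooth hypersurfaces, the convexity of such flat pieces is the basis of Sacksteder's proof \cite{Sa}. In the $C^1$ setting, compare also Korobkov \cite{Ko}.

In the next three lemmas $\Omega$ is convex, $v\in\A_0(\Omega)$, $\Pi$ is an affine two-plane, $D=\Pi\cap\Omega$, and $\tau\ne0$ is parallel to $\Pi$.

\begin{lemma}\label{escape}
Let $H\subset\Pi$ be a closed half-plane with edge parallel to $\tau$, and let $R\subset D\cap H$ be compact. Then every component of $R\cap\{\partial_\tau v\ge c\}$ meets the boundary of $R$ relative to $H$.
\end{lemma}

\begin{proof}
Let $A=D\cap H\cap\{\partial_\tau v\ge c\}$. A component of the compact set $A\cap R$ is the intersection of the relatively open and closed sets containing it. So if the claim fails, there is a nonempty compact set of the form $K=A\cap O$, with $O\subset D$ open.

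Let $x\in K$ be farthest from the edge of $H$, and let $J$ be the component of $O\cap(x+\R\tau)$ containing $x$. Choose a segment $I\subset J$ whose interior contains the compact set $K\cap J$. At its endpoints $\partial_\tau v<c$, so $I$ is a crest. By Proposition \ref{key}, a small translate of $I$ away from the edge still meets $A\cap O=K$. This contradicts the choice of $x$.
\end{proof}

\begin{lemma}\label{chord}
Let $K\subset D$ be connected, and let $a,b\in K$.
\begin{itemize}
\item[(i)] If $b-a$ is parallel to $\tau$ and $\partial_\tau v\le c$ on $K$, then $\partial_\tau v\le c$ on $[a,b]$. The same holds for lower bounds.
\item[(ii)] If the gradient of $v|_D$ is constant on $K$, then $\nabla v$ is constant on $[a,b]$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $c':=\partial_\tau v(x)>c$ for some $x\in(a,b)$. Join $a$ to $b$ by a simple polygonal arc in the open set $D\cap\{\partial_\tau v<c'\}$, meeting the line through $a$ and $b$ in finitely many points. Two consecutive intersection points lie on opposite sides of $x$. The subarc between them lies in a half-plane $H$ bounded by this line. Together with its chord it bounds a compact region $R\subset D\cap H$ containing $x$. The boundary of $R$ relative to $H$ is the subarc, on which $\partial_\tau v<c'$. This contradicts Lemma \ref{escape}. For lower bounds, replace $\tau$ by $-\tau$.

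(ii) By (i), $v$ is affine on $[a,b]$. Now apply Proposition \ref{twist}.
\end{proof}

\begin{lemma}\label{ruling}
Let $z$ be a top of a crest $I\subset D$. On each side of $I$ in $\Pi$ there is a segment issuing from $z$, transversal to $I$, on which $\nabla v$ is constant.
\end{lemma}

\begin{proof}
Take orthonormal coordinates $(s,t)$ on $\Pi$ with $z=0$ and $I=[a,b]\times\{0\}$, the direction of the crest being $(1,0)$. We may assume that $\nabla v(0)=0$ and that the given side is $t>0$. Put $p=v_s$ and $q=v_t$. By Proposition \ref{key}, there is a rectangle $R=[a,b]\times[-\delta,\delta]$ on which $p\le0$, with $p<0$ on its two vertical sides.

For small $\lambda\ne0$, apply Lemma \ref{escape} with $\tau=(1,\lambda)$. The component of $0$ in
$$
R\cap\{t\ge\lambda s\}\cap\{p+\lambda q\ge0\}
$$
misses the vertical sides and the bottom of $R$, so it reaches $\{t=\delta\}$. On this component $\lambda q\ge0$ and $|p|\le C|\lambda|$. Taking Hausdorff limits along sequences $\lambda\to0^\pm$, we obtain continua $K_\pm\subset R\cap\{t\ge0\}$ which join $0$ to $\{t=\delta\}$, with
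$$
p=0\quad\text{and}\quad\pm q\ge0\quad\text{on }K_\pm.
$$

Every point of $K_+$ has the same height $t$ as some point of $K_-$. By Lemma \ref{chord}(i), applied to $K_+\cup K_-$, the function $p$ vanishes between these two points. By Proposition \ref{twist}, $q$ takes the same value at both. Hence $p=q=0$ on $K_+$, and Lemma \ref{chord}(ii) provides the segment.
\end{proof}

Let $u=(\Psi,h):M\to\R^n\times\R$ be a $C^1$ immersion. If $\Psi$ maps an open set $U\subset M$ diffeomorphically onto $\Omega$, we call $v=h\circ(\Psi|_U)^{-1}$ a {\em patch} of $u$.

\begin{proposition}\label{flat}
Assume that $M$ is complete in the induced metric and that all patches of $u$ belong to $\A_0$. Let $z_0\in M$ correspond to a top of a crest of some patch. Then $z_0$ lies on a submanifold of $M$ which is mapped isometrically onto an entire $(n-1)$-plane, and along which the tangent hyperplane is constant.
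\end{proposition}

\begin{proof}
Assume that $\Psi(z_0)=0$. The tangent hyperplane at $z_0$ is the graph of an affine function $\ell$, which we subtract from all patches. Let $M_0\subset M$ be the closed set of points with this same affine tangent hyperplane. Near each point of $M_0$, the map $\Psi$ is a local diffeomorphism.

\medskip
{\em Step 1: a convex set.} Let $C$ be the set of $x\in\R^n$ such that the segment $[0,x]$ lifts under $\Psi$ to a path in $M_0$ starting at $z_0$. The lift is unique, and its image under $u$ is a straight segment. By completeness and the Arzel\`a-Ascoli theorem, $C$ is closed and the endpoint $\sigma(x)$ of the lift is continuous in $x$.

Let $C'\subset C$ be compact and convex, with $0\in C'$. Since $\Psi$ is injective on $\sigma(C')$, there is a patch $v$ around $\sigma(C')$, defined on a convex neighborhood $\Omega$ of $C'$. It satisfies $\nabla v=0$ on $C'$. Lemma \ref{chord}(ii), applied to $[0,x]\cup[x,x']$, gives
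\begin{equation}\label{maximal}
x\in C',\quad x'\in\Omega,\quad\nabla v=0\text{ on }[x,x']\quad\Longrightarrow\quad x'\in C.
\end{equation}

Given $x,y\in C$, consider the set of $\lambda\in[0,1]$ for which the triangle with vertices $0,\lambda x,\lambda y$ lies in $C$. This set is closed and contains $0$. It is also open in $[0,1]$: take a patch around such a triangle, and apply Lemma \ref{chord}(ii) to the two sides through $0$, slightly prolonged. Hence $C$ is convex.

\medskip
{\em Step 2: reduction to a plane.} Use coordinates $(s,y)$ in which the crest has direction $(1,0)$, and let $\pi(s,y)=y$. The endpoints of the crest are not in $C$, so $C$ contains no ray parallel to it. Hence $\pi|_C$ is proper and $\pi(C)$ is closed.

Suppose first that $\pi(C)=\R^{n-1}$. Then $C=\{a(y)\le s\le b(y)\}$, with $a$ convex and $b$ concave. The nonnegative concave function $b-a$ is constant, so $a$ and $b$ are affine. Thus $C$ contains a hyperplane through $0$, which proves the proposition.

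Otherwise there are a unit vector $\xi$ and $T\ge0$ with $\pi(C)\cap[0,\infty)\xi=[0,T]\xi$. We shall derive a contradiction. In the plane of the points $(s,t\xi)$, let
$$
C'=C\cap\{0\le t\le T\}=\{0\le t\le T,\ a(t)\le s\le b(t)\}.
$$
The functions $a,b$ are continuous, since $C'$ is a compact convex planar set. Let $v$ be a patch around $C'$, let $D$ be the plane section of its domain, and put $p=v_s$. By Proposition \ref{twist} and \eqref{maximal}, each $[a(t),b(t)]$ is a maximal interval on which $p(\cdot,t)=0$.

\medskip
{\em Step 3: the crest reaches $t=T$.} Call $t\in[0,T]$ {\em good} if $p(\cdot,t)\le0$ on $[b(t),b(t)+\delta]$ for some $\delta>0$. The value $t=0$ is good. We show that being good is a locally constant property.

Fix $t_*$. By maximality there is $s_1>b(t_*)$ with $p(s_1,t_*)\ne0$. Let $J$ be an interval around $t_*$ in $[0,T]$ on which $b(t)<s_1$, $(s_1,t)\in D$ and $p(s_1,t)\ne0$. Suppose that $t'\in J$ is good and $t''\in J$ is not. We can then choose $s'\in(b(t'),s_1)$, and afterwards $s''\in(b(t''),s_1)$, so that
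$$
\begin{aligned}
&p(\cdot,t')\le0\ \text{ on }[b(t'),s'],&&p(s',t')=:-\eta<0,\\
&p(\cdot,t'')\ge-\eta/2\ \text{ on }[b(t''),s''],\quad&&p(s'',t'')=:c>0.
\end{aligned}
$$

Apply Lemma \ref{escape} to the region $b(t)\le s\le s_1$ between the heights $t''$ and $t'$, with the edge of $H$ at height $t''$. Since $p=0$ on the curve $s=b(t)$, a connected subset of $\{p>0\}$ joins $(s'',t'')$ within this region to $\{t=t'\}$ or to the side $\{s=s_1\}$. In the second case $p>0$ on that whole side, and we add it to the set. In both cases the set contains a point $(\bar s,t')$, and necessarily $\bar s>s'$.

Now add the segment $[b(t''),s'']\times\{t''\}$ and the set $C'$. We obtain a connected set on which $p\ge-\eta/2$, and which contains $(b(t'),t')$ and $(\bar s,t')$. Lemma \ref{chord}(i) gives $p(s',t')\ge-\eta/2$, which is false.

Hence $T$ is good. The same argument applies to the left of $a(t)$. By maximality, $(b(T),T)$ is then a top of a crest. Lemma \ref{ruling} and \eqref{maximal} produce a point of $C$ in our plane with $t>T$. This contradicts the choice of $T$.
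\end{proof}

\section{Isometric immersions of manifolds of nonnegative curvature}\label{s4}

\subsection{The Gauss equation as a weak inequality}

\begin{proposition}\label{gauss}
Let $g\in C^1$ satisfy $\sec_g\ge\kappa\ge0$, and let $u$ be a $C^1$ isometric immersion of $(M,g)$ into $\R^{n+1}$ satisfying {\rm(B)}. Then every patch of $u$ belongs to $\A_\kappa$.
\end{proposition}

\begin{proof}
Let $v=h\circ(\Psi|_U)^{-1}$ be a patch on $\Omega$, and let $V\Subset\Omega$. Choose open sets with $(\Psi|_U)^{-1}(\overline V)\subset U_1\Subset U_2\Subset U$. Any smooth map sufficiently $C^1$-close to $\Psi$ is a chart on $U_2$. We mollify in such a chart, and let $\e\to0$ along the sequence given by Lemma \ref{comm} for $u$ on $U_1$.

For small $\e$, the map $\Psi_\e$ is a diffeomorphism of $U_1$ onto a neighborhood of $\overline V$, and $v^\e:=h_\e\circ\Psi_\e^{-1}\to v$ in $C^1(\overline V)$. The smooth immersion $u_\e$ induces the metric $g^\e=g_\e+r^\e$. Given $e,\xi,\Phi$ as in \eqref{class}, put
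$$
X=(\nabla\Psi_\e)^{-1}e,\qquad Y=(\nabla\Psi_\e)^{-1}\xi,\qquad P=(\nabla\Psi_\e)^{-T}\nabla h_\e,
$$
$$
T^\e=\Phi(\Psi_\e,P)\,(1+|P|^2)\,|\det\nabla\Psi_\e|\ X\otimes Y\otimes Y\otimes X.
$$
The tensor $T^\e$ is a fixed smooth function of $(u_\e,\nabla u_\e)$, with compact support in $U_1$. Hence $|T^\e|\le C$ and $|\nabla T^\e|\le C(1+|\nabla^2u_\e|)$. The classical Gauss equation for the graph of $v^\e$ and a change of variables give
$$
\int_V\Phi(x,\nabla v^\e)\,[v^\e]_{e,\xi}\,dx=\int_{U_1}\Rm(g^\e):T^\e.
$$

By \eqref{riem},
$$
\Rm(g^\e)=\Rm(g)_\e+Lr^\e+\big(Q(g^\e,\nabla g^\e)-Q(g,\nabla g)_\e\big).
$$
One integration by parts and Lemma \ref{comm} show that $\int Lr^\e:T^\e\to0$. Moreover $g^\e\to g$ uniformly and, by the same lemma, in $W^{1,2}(U_1)$. So the last term tends to $0$ in $L^1(U_1)$.

Finally, we mollify the curvature bound for constant vector fields. This gives a pointwise inequality for $\Rm(g)_\e$, valid for all pairs of vectors, into which we insert $X(x),Y(x)$. The graph metric dominates the Euclidean metric of $\R^n$, so the uniform limit of $|X\wedge Y|^2_g$ is at least $|e\wedge\xi|^2$. Therefore
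$$
\liminf_{\e\to0}\int_{U_1}\Rm(g)_\e:T^\e\ge\kappa\,|e\wedge\xi|^2\int_V\Phi(x,\nabla v)\,(1+|\nabla v|^2)\,dx,
$$
which implies \eqref{class}.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
After a rigid motion, a neighborhood of any given point is a patch over a ball. By Propositions \ref{gauss} and \ref{convex}, this patch is strictly convex up to sign.

Let now $n=2$ and let $g$ be smooth. Pogorelov's regularity theorem \cite[Chapter II]{Po} says that a convex surface with a smooth metric of positive curvature is smooth. So $u$ is locally an isometry between smooth Riemannian surfaces, and it is therefore smooth. \qed

\subsection{Proof of Theorem \ref{global}}
We use three known results.
\begin{itemize}
\item[(a)] For $n\ge2$, a complete, connected, locally convex immersed topological hypersurface of $\R^{n+1}$ is embedded onto the boundary of a convex body or is a cylinder over a plane curve \cite{JN}. Here locally convex means that each point has a neighborhood which is mapped homeomorphically onto an open subset of the boundary of a convex body.
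\item[(b)] A $C^1$ metric with $\sec_g\ge0$ has locally nonnegative curvature in the sense of Alexandrov \cite[Theorem 3.1]{EKOV}. If it is complete and contains a line, it therefore splits isometrically as $\R\times N$ along this line \cite[Theorems 10.3.1 and 10.5.1]{BBI}.
\item[(c)] An isometry between $C^1$ Riemannian metrics is of class $C^2$ \cite{CH}.
\end{itemize}

By Proposition \ref{gauss}, all patches of $u$ and of its rotations lie in $\A_0$. If none of them has a crest, then $u$ is locally convex by Proposition \ref{convex}, and (a) gives the required alternative.

Otherwise, Proposition \ref{flat} provides a submanifold mapped isometrically onto an $(n-1)$-plane. We may assume that this plane passes through the origin, and we argue as Hartman does in \cite{Ha}. For a unit vector $\xi$ in the plane, let $\gamma$ be the unit speed curve in this submanifold with $u(\gamma(t))=t\xi$. Since $u$ is $1$-Lipschitz, $\gamma$ is a line. By (b), $M=\R\times N$ with $\gamma(t)=(t,z_0)$. The $1$-Lipschitz function $\phi=\xi\cdot u$ satisfies
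$$
|\phi(t,z)-t'|^2\le|t-t'|^2+\operatorname{dist}(z,z_0)^2\qquad\text{for all }t'\in\R.
$$
Letting $t'\to\pm\infty$ gives $\phi(t,z)=t$. So $|\nabla\phi|_g=1$, which means that $\xi$ is everywhere tangent to the immersion. Hence $u$ is cylindrical.

It remains to see that $\Rm(g)=0$ when $u$ is cylindrical. Parametrizing the profile curve by arc length, we obtain local isometries $\Theta$ from $(M,g)$ into $\R^n$. They are $C^2$ by (c). The flat metrics $\nabla\Theta_\e^T\nabla\Theta_\e$ then converge to $g$ in $C^1$, and so $\Rm(g)=0$. \qed

\section{Proofs of Theorem \ref{ma} and Corollary \ref{half}}\label{s5}

\begin{proof}[Proof of Theorem \ref{ma}]
In case (i), Lemma \ref{maclass} and Proposition \ref{convex} show that $v$ is strictly convex or strictly concave near each point. Since $\Omega$ is connected, the same alternative holds everywhere.

In case (ii) we have $v\in\A_0(\R^2)$, and by Proposition \ref{convex} it suffices to exclude crests. If there is one, Proposition \ref{flat}, applied to the graph of $v$, gives a line $\Lambda$ on which $\nabla v$ is constant. Let $Z$ be the union of all lines parallel to $\Lambda$ with this property. Suppose that the closed set $Z$ is not the whole plane, and let $D$ be a component of its complement. Then $D$ is an open strip or half-plane.

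A top of a crest contained in $D$ would lie on a line of constant gradient, and this line would have to cross $\Lambda$. By Lemma \ref{chord}(ii), $\nabla v$ would then be constant on $\R^2$, which is absurd. So $v$ is convex or concave on $\overline D$. Being affine on a boundary line of $D$, it is affine on all parallel lines in $D$. Proposition \ref{twist} gives $D\subset Z$, a contradiction. Thus $Z=\R^2$. But then $\det\nabla^2v_\e=0$ for all $\e$, and $f=0$, against our assumption.

In both cases we may now assume that $v$ is locally convex. The functions $\det\nabla^2v_\e$ converge to the Alexandrov measure of $v$, by its weak continuity. They also converge to $f$ in $\mathcal D'$, since $\nabla v_\e\to\nabla v$ locally uniformly. So the two agree. Finally, strictly convex Alexandrov solutions with positive $C^{0,\beta}$ data are locally $C^{2,\beta}$ \cite{Ca}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{half}]
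Convex functions have gradients in $BV_{loc}$. By \eqref{interp}, $v$ therefore satisfies (B) on the open set $\Omega\setminus S$. Together with Theorem \ref{ma}, this proves the first assertion. It also shows that $v$ is convex or concave on each disk in $\Omega\setminus S$.

Assume that all compact subsets of $S$ have upper Minkowski dimension less than $3\alpha$. Fix $V\Subset V'\Subset\Omega$, and choose $d\in(1+\alpha,3\alpha)$ larger than the dimension of $S\cap\overline{V'}$. The points of $V$ within distance $C\e$ of $S$ have area $O(\e^{2-d})$. They contribute $O(\e^{2+3\alpha-d})$ to $\int_Vd_\e^3$.

For $C$ large, the rest of $V$ is covered by Whitney disks $B_\rho$ of dyadic radii $\rho\ge\e$, with $B_{3\rho}\subset V'\setminus S$ and with $O(\rho^{-d})$ disks of each radius. By convexity and the divergence theorem, $|\nabla^2v|(B_{2\rho})=O(\rho^{1+\alpha})$. Hence, by \eqref{interp} with $p=1$, these disks contribute at most a constant times
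$$
\e^{2\alpha}\cdot\e\sum_{\rho\ge\e}\rho^{1+\alpha-d}=O(\e^{2+3\alpha-d}).
$$
Since $d<3\alpha$, condition (B) holds on $\Omega$, and so $S$ is empty.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bo} Yu.\,F. Borisov, {\em On the connection between the spatial form of smooth surfaces and their intrinsic geometry}, Vestnik Leningrad. Univ. 14 (1959).
\bibitem{BBI} D. Burago, Yu. Burago and S. Ivanov, {\em A course in metric geometry}, Amer. Math. Soc., 2001.
\bibitem{Ca} L. Caffarelli, {\em Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation}, Ann. of Math. 131 (1990).
\bibitem{CH} E. Calabi and P. Hartman, {\em On the smoothness of isometries}, Duke Math. J. 37 (1970).
\bibitem{CHI} W. Cao, J. Hirsch and D. Inauen, {\em A Nash-Kuiper theorem for isometric immersions beyond Borisov's exponent}, arXiv:2503.13867.
\bibitem{CCFS} A. Cheskidov, P. Constantin, S. Friedlander and R. Shvydkoy, {\em Energy conservation and Onsager's conjecture for the Euler equations}, Nonlinearity 21 (2008).
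\bibitem{CET} P. Constantin, W. E and E. Titi, {\em Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).
\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., {\em $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, Abel Symp. 7, Springer, 2012; and the authors' errata.
\bibitem{EKOV} D. Er\"os, M. Kunzinger, A. Ohanyan and A. Vardabasso, {\em Distributional sectional curvature bounds for Riemannian metrics of low regularity}, arXiv:2503.17337.
\bibitem{Gr} M. Gromov, {\em Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems}, Bull. Amer. Math. Soc. 54 (2017).
\bibitem{Ha} P. Hartman, {\em On the isometric immersions in Euclidean space of manifolds with nonnegative sectional curvatures II}, Trans. Amer. Math. Soc. 147 (1970).
\bibitem{HN} P. Hartman and L. Nirenberg, {\em On spherical image maps whose Jacobians do not change sign}, Amer. J. Math. 81 (1959).
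\bibitem{HV} P. Hornung and I. Vel\v ci\'c, {\em Regularity of intrinsically convex $W^{2,2}$ surfaces and a derivation of a homogenized bending theory of convex shells}, J. Math. Pures Appl. 115 (2018).
\bibitem{JN} L. Jonker and R. Norman, {\em Locally convex hypersurfaces}, Canad. J. Math. 25 (1973).
\bibitem{Ko} M. Korobkov, {\em Properties of the $C^1$-smooth functions with nowhere dense gradient range}, Siberian Math. J. 48 (2007).
\bibitem{LMP} M. Lewicka, L. Mahadevan and M.\,R. Pakzad, {\em The Monge-Amp\`ere constraint: matching of isometries, density and regularity, and elastic theories of shallow shells}, Ann. Inst. H. Poincar\'e C 34 (2017).
\bibitem{LP} M. Lewicka and M.\,R. Pakzad, {\em Convex integration for the Monge-Amp\`ere equation in two dimensions}, Anal. PDE 10 (2017).
\bibitem{NN} I. Newell and L. Nguyen, {\em Cartan's and Gauss's equations and rigidity theorems for isometric embeddings in low Sobolev regularity}, arXiv:2607.02412.
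\bibitem{Pa} M.\,R. Pakzad, {\em Convexity of weakly regular surfaces of distributional nonnegative intrinsic curvature}, J. Funct. Anal. 287 (2024).
\bibitem{Po} A.\,V. Pogorelov, {\em Extrinsic geometry of convex surfaces}, Amer. Math. Soc., 1973.
\bibitem{Sa} R. Sacksteder, {\em On hypersurfaces with no negative sectional curvatures}, Amer. J. Math. 82 (1960).
\bibitem{Sv} V. \v Sver\'ak, {\em On regularity for the Monge-Amp\`ere equation without convexity assumptions}, preprint, Heriot-Watt University, 1991.
\end{thebibliography}

\end{document}
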